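\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hst}{h_{\mathrm{st}}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
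\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Finiteness of curves dominated by Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a de Franchis--Severi theorem that is uniform over all the Shimura curves $X_1^D(N)$. If $X_1^D(N)$ maps onto a curve of genus $g\ge2$ over a number field of degree $n$, then $D$ is bounded in terms of $g$ and $n$, and the map factors through a degeneracy map to a level bounded in terms of $g$ and $n$. Thus, over a given number field, the $X_1^D(N)$ together dominate only finitely many curves of each genus $g\ge2$, and only finitely many hyperelliptic curves. The main tool is a lower bound, exponential in the Faltings height, for the polarization degree of every simple abelian subvariety of the Jacobian, new or old.
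\end{abstract}

\maketitle

\section{Introduction}

All curves in this article are \textsf{nice}, that is, smooth, projective, and geometrically integral. In characteristic $0$, a curve of genus $g\ge2$ can be rebuilt from $O(g)$ terms of the expansions of its regular $1$-forms at one point. This was shown for a rational point in \cite[Section~2.1]{BGGP} and for a nonrational point in \cite{BCPS}. The method was devised for a finiteness problem: \cite[Conjecture~1.1]{BGGP} predicts that only finitely many curves of genus $g$ over $\Q$ are dominated by some $X_1(N)$. Since expansions at the cusp $\infty$ consist of Hecke eigenvalues, the method gives finiteness when the $1$-forms are new, or when $N$ lies in certain restricted sets \cite[Theorems~1.3 and~1.5]{BGGP}.

We solve the corresponding problem for the Shimura curves $X_1^D(N)$, with both the discriminant $D$ and the level $N$ varying. We prove finiteness of the maps, up to degeneracy maps, as well as of their targets; see Theorem~\ref{T:main}. The conjecture above is a consequence of the case $D=1$. (For quotients by Atkin--Lehner involutions, finiteness follows from gonality bounds \cite{Abr}, and those of small genus or gonality are studied in \cite{PS,AH}. Our maps are arbitrary.)

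When $D>1$, there is no cusp and no rational point. Expansions at a nonrational point still determine the target, but nothing confines their coefficients to a finite set. We compare degrees instead. A map to a curve of genus at least $2$ has degree at most the hyperbolic area of the source, whereas Theorem~\ref{T:degree} shows that maps to abelian varieties of large Faltings height have much larger degree.

For an elliptic curve at the level of its conductor, such a degree bound is known on $X_0(N)$ \cite{Wat}, and the work of Ribet--Takahashi \cite{RT} and Pasten \cite{Pas} compares the degrees on $X_0(N)$ and on Shimura curves. Like them, we pass between discriminants using Ribet's exact sequence of character groups. (For comparisons in higher dimension, see \cite{Kha,Hel,Ham}.) Three further problems arise here. First, the error in the comparison must be controlled at all primes together, including Eisenstein primes and primes where the Hecke order is not maximal, with no analogue of Mazur's isogeny theorem available. Lemma~\ref{L:centers} does this. Second, the bound must hold for oldforms with no loss in $N$, however many prime factors $N$ has. This is arranged in Section~\ref{S:degree}. Third, bounding the level of a map requires a different argument, given in Section~\ref{S:level}.

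\section{Shimura curves}\label{S:Shimura}

Let $\calB$ be the indefinite quaternion algebra over $\Q$ of discriminant $D\ge1$. Fix a maximal order, and identify its completion with $\mathrm{M}_2(\Z_\ell)$ for each $\ell\nmid D$. For $N$ prime to $D$, let $U_1(N)\subset U_0(N)$ be the groups of units of the profinite completion of the order that are congruent modulo $N$ to $\mat{*}{*}{0}{1}$ and $\mat{*}{*}{0}{*}$, respectively. They define nice curves $X_1^D(N)\to X_0^D(N)$ over $\Q$. If $D=1$, we add the cusps and use the model on which $\infty$ is rational. Whenever $rN_0\mid N$, the matrix $\diag(r,1)$ gives a \textsf{degeneracy map}
\[
\beta_r\colon X_1^D(N)\to X_1^D(N_0)
\]
over $\Q$. For $D=1$, it is induced by $\tau\mapsto r\tau$ on the upper half plane $\hh$.

A weight $2$ newform $f=\sum a_nq^n$ has a coefficient field $E_f$ and a simple abelian variety $A_f$ over $\Q$, of dimension $[E_f:\Q]$, with $\End(A_f)\otimes\Q=E_f$. By Eichler--Shimura and Jacquet--Langlands, $\Jac X_1^D(N)$ is isogenous to a product of varieties $A_f$, and
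\begin{equation}\label{E:old}
\HH^0(X_1^D(N)_\C,\Omega^1)=\bigoplus_f\ \bigoplus_{r\,:\,rN_f\mid N}\C\,\beta_r^*\omega_f .
\end{equation}
Here $f$ runs over the newforms of level $DN_f$, with $N_f\mid N$, whose character is unramified at $D$, and $\omega_f$ is the corresponding eigenform on $X_1^D(N_f)$. For $D=1$, we take $\omega_f=f\,dq/q$. For $\ell\nmid DN$, the Hecke operator $T_\ell$ acts on the $A_f$-isotypic part through $a_\ell\in E_f$. Any cofinite set of the $a_\ell$ generates $E_f$ and determines $f$. (The opposite convention for $T_\ell$ replaces $f$ by its complex conjugate, and so does not change $A_f$.)

If $Y$ is the compactified quotient of $\hh$ by a congruence subgroup of the norm $1$ group of $\calB$, let $\vol Y$ be the hyperbolic area of that quotient. By \cite{Abr}, the complex gonality satisfies
\begin{equation}\label{E:gon}
\gon Y\gg\vol Y,
\end{equation}
with an absolute constant. If $\phi\colon Y\to X$ is a nonconstant morphism and $X$ has genus $g\ge2$, then Riemann--Hurwitz and Gauss--Bonnet give
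\begin{equation}\label{E:RH}
4\pi(g-1)\deg\phi\le\vol Y .
\end{equation}
Finally, by \cite[Proposition~2.11]{BGGP}, such a $\phi$ factors through a nonconstant morphism $\beta\colon Y\to Y_0$ as soon as
\begin{equation}\label{E:factor}
\phi^*\HH^0(X,\Omega^1)\subset\beta^*\HH^0(Y_0,\Omega^1).
\end{equation}
In particular, $\phi^*\HH^0(X,\Omega^1)$ determines the function field of $X$ as a subfield of that of $Y$.

\section{Main theorem}

\begin{theorem}\label{T:main}
For each $g\ge2$ and $n\ge1$, there is a constant $C$ with the following property. Let $X$ be a curve of genus $g$ over a number field $k$ of degree $n$, and let $\phi\colon X_1^D(N)_k\to X$ be a nonconstant morphism. Then $D\le C$, and $\phi=\phi_0\circ\beta_r$ for some $N_0\le C$, some $r$ with $rN_0\mid N$, and some $k$-morphism $\phi_0\colon X_1^D(N_0)_k\to X$.
\end{theorem}

\begin{corollary}\label{C:main}
Fix a number field $k$ and an integer $G\ge2$. Let $D$ and $N$ both vary.
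\begin{enumerate}
\item[(a)] Up to $k$-isomorphism, only finitely many curves of genus $G$ over $k$ are dominated by some $X_1^D(N)_k$.
\item[(b)] The same holds for curves of genus at least $2$ and gonality at most $G$.
\item[(c)] Up to isomorphism, only finitely many complex curves of genus at least $2$ and gonality at most $G$ are dominated by some $X_0^D(N)_\C$ with $N$ squarefree.
\end{enumerate}
\end{corollary}

For an abelian variety $A$ over $\Q$, let $h(A)=-\frac12\log\int_{A(\C)}|\omega\wedge\bar\omega|$, where $\omega$ generates the invariant differentials of top degree on the N\'eron model over $\Z$. This is the Faltings height of $A$ over $\Q$. For an abelian subvariety $B$ of a Jacobian, let $\chi(B)$ be the square root of the degree of the induced polarization. Equivalently, $\chi(B)$ is the volume of $B(\C)$ for the Riemann form.

\begin{theorem}\label{T:degree}
For each $d\ge1$ and $\eps>0$, there is $c>0$ such that, for all $D$ and $N$, every $\Q$-simple abelian subvariety $B\subset\Jac X_1^D(N)$ of dimension $d$ satisfies
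\[
\chi(B)\ \ge\ c\,\bigl(\vol X_1^D(N)\bigr)^d\,e^{(2-\eps)h(B)} .
\]
\end{theorem}

\begin{remark}
For $d=1$, it follows that a nonconstant $\Q$-morphism from any $X_1^D(N)$ to an elliptic curve of minimal discriminant $\Delta$ has degree $\gg_\eps|\Delta|^{1/6-\eps}\vol X_1^D(N)$.
\end{remark}

\begin{remark}
We do not make the constants effective. Nor do we treat level structure at primes dividing $D$, quaternion algebras over larger totally real fields, or $k=\C$ beyond Corollary~\ref{C:main}(c).
\end{remark}

\section{Theoretical lemmas}

Implied constants may depend on the dimensions of the abelian varieties, on the degrees of their ground fields, and on $\eps$. Let $\hst$ be the stable Faltings height. It is bounded below in terms of the dimension, and $\hst\le h$ over $\Q$. Put $H(A)=\max(2,h(A))$.

\begin{lemma}[Masser--W\"ustholz, Gaudron--R\'emond]\label{L:MW}
Let $A$ be an abelian variety over a number field $K$, and let $H\ge\max(2,\hst(A))$.
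\begin{enumerate}
\item[(a)] If $A'$ is $K$-isogenous to $A$, there is a $K$-isogeny $A\to A'$ of degree at most $H^{O(1)}$.
\item[(b)] $A$ has a polarization over $K$ of degree at most $H^{O(1)}$.
\item[(c)] Given a polarization of degree $\delta$, the space $\End_K(A)\otimes\Q$ is spanned by endomorphisms whose operator norms on $\Lie A_\C$ are at most $(\delta H)^{O(1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is in \cite{MW95}, and (a) and (b) are in \cite{GR}. For $\delta=1$, the main theorem of \cite{MW94} bounds the discriminant of the Rosati form on $\End_K(A)$ by $H^{O(1)}$. This form is integral and positive definite, so Minkowski's second theorem gives (c). Zarhin's isogeny $A^8\to(A\times A^\vee)^4$ has principally polarized target, has degree $\delta^4$, and is an isometry on Lie algebras. It reduces the general case to $\delta=1$.
\end{proof}

An isogeny of degree $m$ changes $h$ and $\hst$ by $O(\log m)$. So if $A$ and $A'$ are $\Q$-isogenous, then
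\begin{equation}\label{E:isog}
h(A')=h(A)+O(\log H(A)).
\end{equation}

We next recall some facts from \cite{SGA}. If $A$ is semistable at $p$, let $\Lambda_p(A)$ be the character group of the maximal torus in the geometric special fiber of its N\'eron model. There is a functorial monodromy pairing $\Lambda_p(A)\times\Lambda_p(A^\vee)\to\Z$, whose discriminant $c_p(A)$ is the number of geometric components of that fiber. A principal polarization turns it into a positive definite form on $\Lambda_p(A)$. For every prime $\ell$, including $\ell=p$, the module $\Hom(\Lambda_p(A),\Z_\ell(1))$ is a saturated submodule of the Tate module $T_\ell A$. Call $A$ \textsf{toric} at $p$ if $\Lambda_p(A)$ has rank $\dim A$. In that case there is a functorial exact sequence
\begin{equation}\label{E:Tate}
0\to\Hom(\Lambda_p(A),\Z_\ell(1))\to T_\ell A\to\Lambda_p(A^\vee)\otimes\Z_\ell\to0 .
\end{equation}

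\begin{lemma}\label{L:height}
Let $A$ be an abelian variety over $\Q$.
\begin{enumerate}
\item[(a)] The product of $c_p(A)$ over the primes where $A$ is toric is $\ll e^{\eps H(A)}$.
\item[(b)] If $A=A_f$ with $f$ of level $M$, then $\log M\ll H(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d=\dim A$. Over $K=\Q(A[15])$, the principally polarized variety $Z=(A\times A^\vee)^4$ is semistable, and $\hst(Z)=8\hst(A)$. The height formula of de Jong and Shokrieh \cite{dJS} implies $\sum_vI_v\log\Nm v\ll H(A)$. Here $v$ runs over the finite places of $K$, and $I_v$ is the mean of the squared norm over the Voronoi cell of the character lattice of $Z$ at $v$. If that lattice has rank $t\ge1$ and discriminant $c$, then comparison with a ball of the same volume gives $I_v\gg c^{1/t}$.

(a) We obtain $\sum_{p\text{ toric}}c_p(A)^{1/d}\log p\ll H(A)$. Fix $\eta>0$. If $p$ is large, then $\log c\le\eta\,c^{1/d}\log p$ for all $c\ge1$. For each of the finitely many other $p$, this holds up to $O_\eta(1)$. Sum over $p$.

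(b) We also obtain that the sum of $\log p$ over the semistable bad primes is $\ll H(A)$. A prime that is not semistable contributes at least $(\log p)/[K:\Q]$ to $h(A)-\hst(A)$, because the base change map of N\'eron models kills the unipotent part of the special fiber. Hence $\sum_{p\mid M}\log p\ll H(A)$, as in \cite{Paz}. The conductor of $A$ is $M^d$ \cite{Car}, and its exponents are bounded in terms of $d$ \cite{BK}.
\end{proof}

The next lemma is a form of a standard calculation; compare \cite{RT,CS}.

\begin{lemma}\label{L:monodromy}
Let $J$ be a Jacobian that is semistable at $p$, and let $i\colon B\hookrightarrow J$ be an abelian subvariety that is toric at $p$. Let $V_B\subset\Lambda_p(J)_\Q$ be the span of $(i^\vee)^*\Lambda_p(B^\vee)$. Then
\[
\chi(B)/c_p(B)\ \le\ \disc\bigl(\Lambda_p(J)\cap V_B\bigr)\ \le\ \chi(B)\,c_p(B).
\]
\end{lemma}

\begin{proof}
Let $L=\Lambda_p(J)\cap V_B$ and $L'=(i^\vee)^*\Lambda_p(B^\vee)$. The polarization $i^\vee i$ is symmetric, so by \eqref{E:Tate} its degree is the square of the index of the map $\Lambda_p(B^\vee)\to\Lambda_p(B)$ that it induces. That index is therefore $\chi(B)$. Since $\langle x,(i^\vee)^*y\rangle=\langle i^*x,y\rangle$, we get $\disc L'=\chi(B)c_p(B)$.

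For each $\ell$, the module $\Hom(\Lambda_p(B),\Z_\ell(1))$ is saturated in $T_\ell B$, hence in $T_\ell J$. So $i^*\colon\Lambda_p(J)\to\Lambda_p(B)$ is surjective. Its kernel is orthogonal to $V_B$. Thus the pairing embeds $L$ in $\Hom(\Lambda_p(B),\Z)$, in which $L'$ has index $c_p(B)$. Hence $1\le[L:L']\le c_p(B)$, and $\disc L=\disc L'/[L:L']^2$.
\end{proof}

We will need to bound $\prod_p c_p(B_p)$, where $B_p$ is a \emph{different} member of one isogeny class for each $p$. Lemma~\ref{L:MW}(a) would lose a power of the height at every $p$, which is too much. The following lemma avoids that loss.

\begin{lemma}\label{L:centers}
The $\Q$-isogeny class of $A_f$ has members $A'$ and $A''$ such that $c_p(B)$ divides $c_p(A')c_p(A'')$ for every member $B$ and every prime $p$ at which $A_f$ is toric.
\end{lemma}

\begin{proof}
Let $E=E_f$. Fix a prime $\ell$ and a generator of $\Z_\ell(1)$. Write $V=T_\ell A_f\otimes\Q=\bigoplus_{\lambda\mid\ell}V_\lambda$. Each $V_\lambda$ is an irreducible $2$-dimensional Galois representation over $E_\lambda$ \cite{Rib77}. Let $R$ be the $\Z_\ell$-span of the image of Galois in $\End V$. The $R$-stable lattices in $V$ are the Tate modules of the members of the isogeny class.

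For a toric prime $p$, the monodromy pairing maps the right term of \eqref{E:Tate} to the left term. This defines an $(E\otimes\Q_\ell)$-linear endomorphism $\nu$ of $V$, with $\nu^2=0$, whose image $W=\bigoplus W_\lambda$ is free of rank $1$. By functoriality, $\nu$ preserves each stable lattice $T=T_\ell B$, and the $\ell$-part of $c_p(B)$ is $[T\cap W:\nu T]$.

Fix $\lambda$, with ring of integers $\OO_\lambda$, valuation $v$, and uniformizer $\varpi$. The homothety classes of stable $\OO_\lambda$-lattices in $V_\lambda$ form a finite subtree of the Bruhat--Tits tree. Choose a longest path in it, represented by $L_i=\langle e_1,\varpi^ie_2\rangle$ for $0\le i\le\Delta$. Put $L_\lambda'=L_{\lfloor\Delta/2\rfloor}$ and $L_\lambda''=L_{\lceil\Delta/2\rceil}$. These do not depend on $p$. For a stable $\OO_\lambda$-lattice $L$, let $m(L)\ge0$ be the length of $(L\cap W_\lambda)/\nu L$, which is the largest $m$ with $\nu L\subset\varpi^mL$. We claim that
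\begin{equation}\label{E:center}
m(L)\le m(L_\lambda')+m(L_\lambda'').
\end{equation}
Write $\nu=\mat{a}{b}{c}{-a}$ in the basis $e_1,e_2$. Since $a^2=-bc$, we have $m(L_i)=\min(v(b)+i,\,v(c)-i)$. The cases $i=0$ and $i=\Delta$ give $v(b)\ge0$ and $v(c)\ge\Delta$. If $\Delta$ is odd, one of these is strict, because $v(b)+v(c)$ is even or infinite. For either parity of $\Delta$, it follows that $m(L_\lambda')+m(L_\lambda'')\ge\Delta$. Since the path is longest, the distances from $L$ to $L_\lambda'$ and to $L_\lambda''$ have sum at most $\Delta$. Also, $m$ changes by at most $1$ along an edge. So $2m(L)\le m(L_\lambda')+m(L_\lambda'')+\Delta$, which proves \eqref{E:center}.

Now let $T=T_\ell B$, which need not be stable under the maximal order of $E$. For $r\in R$, the operator $\nu r$ acts on $W$ as the scalar $\tr(\nu r)\in E\otimes\Q_\ell$, and it maps $T\cap W$ into $\nu T$. Hence $[T\cap W:\nu T]$ divides the norm of $\tr(\nu r)$. The same holds after extending scalars from $\Z_\ell$ to an unramified extension. Let $\mu_\lambda$ be the least $\lambda$-adic valuation of $\tr(\nu r)$ for $r\in R$. Over an extension whose residue field has more than $[E:\Q]$ elements, one $r$ attains these minima at all primes simultaneously, since it need only avoid at most $[E:\Q]$ proper subspaces modulo $\ell$. Therefore
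\[
[T\cap W:\nu T]\quad\text{divides}\quad\prod_{\lambda\mid\ell}(\Nm\lambda)^{\mu_\lambda}.
\]
For nonzero $w\in W_\lambda$, the stable lattice $L=\OO_\lambda Rw$ contains $w$ and has $\nu L=\varpi^{\mu_\lambda}\OO_\lambda w$. Thus $\mu_\lambda\le m(L)\le m(L_\lambda')+m(L_\lambda'')$.

The isogeny class is finite, so only finitely many $\ell$ divide any $c_p(B)$. Choose $A'$ and $A''$ with Tate modules $\bigoplus L_\lambda'$ and $\bigoplus L_\lambda''$ at these $\ell$.
\end{proof}

\begin{lemma}[Ribet]\label{L:Ribet}
Let $N\ge5$, and let $p\ne p'$ be primes not dividing $DN$. Let $J=\Jac X_1^{Dpp'}(N)$. Let $Y'$ be the curve of discriminant $D$ and level $U_1(N)\cap U_0(pp')$, and let $J'=\Jac Y'$. Then $J$ is toric at $p$ and $p'$, the variety $J'$ is semistable at $p'$, and there is an isometric embedding $\Lambda_p(J)\hookrightarrow\Lambda_{p'}(J')$ that has saturated image and commutes with $T_\ell$ for $\ell\nmid DNpp'$.
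\end{lemma}

\begin{proof}
This is Ribet's exact sequence \cite[Theorem~4.1]{Rib90}; see \cite{RT} and \cite[Section~5]{Hel} for general $D$ and level structure. We recall why the pairings agree. Let $\Sigma$ be the double coset space of level $U_1(N)\cap U_0(p)$ for the definite quaternion algebra of discriminant $Dp'$. By \v{C}erednik--Drinfeld \cite{BC}, the dual graph of $X_1^{Dpp'}(N)$ at $p$ is bipartite with edge set $\Sigma$. By Deligne--Rapoport and Buzzard \cite{Buz}, the dual graph of $Y'$ at $p'$ has two vertices and edge set $\Sigma$. Since $N\ge5$, all edges have length $1$. So the two character groups are the cycle groups of these graphs, with the standard inner product of $\Z^\Sigma$. The first is saturated in $\Z^\Sigma$ and lies in the second, which is the degree $0$ subgroup.
\end{proof}

Our last two lemmas concern $X_1(N)$ with $N\ge5$. The first refines the usual proof that Manin constants are integers \cite{Edi}.

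\begin{lemma}\label{L:integral}
Let $\psi\colon X_1(N)\to A$ be a $\Q$-morphism to an abelian variety, with $\psi(\infty)=0$. Write $\psi^*\omega=d\bigl(\sum_{n\ge1}b_n(\omega)q^n\bigr)$ for $\omega\in\HH^0(A,\Omega^1)$. Suppose that the linear form $b_n$ is zero for every proper divisor $n$ of $s$. Then $b_s(\omega)\in\Z$ for every N\'eron differential $\omega$.
\end{lemma}

\begin{proof}
The curve $X_1(N)$ has a smooth, nonproper model over $\Z$ whose completion along $\infty$ has coordinate ring $\Z[[q]]$ \cite[Sections~9.3 and~12.3]{DI}. By the N\'eron property, $\psi$ gives a point $t\in(q\Z[[q]])^d$ of the formal group of the N\'eron model, where $d=\dim A$. By successive approximation, $t$ is a convergent sum, for the formal group law, of points $x_nq^n$ with $x_n\in\Z^d$. Thus $\log t=\sum_n\log(x_nq^n)$, and the $n$th summand is $x_nq^n$ plus a series in $q^{2n},q^{3n},\ldots$. The components of $\log t$ are the series $\sum b_n(\omega)q^n$, for $\omega$ in a basis of the N\'eron differentials. By induction, $x_n=0$ for each proper divisor $n$ of $s$. So the coefficient of $q^s$ in $\log t$ is $x_s$.
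\end{proof}

For regular $1$-forms on a curve $Y$ as in Section~\ref{S:Shimura}, put $\langle\omega,\omega'\rangle=(\vol Y)^{-1}\,i\int_Y\omega\wedge\bar\omega'$. This does not change on passing to a higher level. Let $f$ have level $M\mid N$. Take a variable $z_\ell$ for each prime $\ell\mid N$, and write $z^{(r)}=\prod_\ell z_\ell^{v_\ell(r)}$. For a polynomial $P=\sum_{r\mid N/M}c_rz^{(r)}$, put $P\omega_f=\sum c_r\beta_r^*\omega_f$.

\begin{lemma}\label{L:norm}
There are functions $w_{f,\ell}$ of mean $1$ on the unit circle such that
\[
\|P\omega_f\|^2=\|\omega_f\|^2\int|P|^2\prod_{\ell\mid N}w_{f,\ell}(z_\ell)
\qquad\text{and}\qquad
w_{f,\ell}\ge\kappa_\ell:=\left(\frac{1-\ell^{-1/2}}{1+\ell^{-1/2}}\right)^4 .
\]
The integral is over the unit torus, with its Haar probability measure.
\end{lemma}

\begin{proof}
We have $P\omega_f=d(\sum b_nq^n)$ with $b_n=\sum_{rm=n}c_ra_m/m$. By Rankin--Selberg, $\|P\omega_f\|^2$ is an absolute constant times the residue of $\sum|b_n|^2n^{-s}$ at $s=0$. This series is the product of a sum over $n$ prime to $N$, which is independent of $P$, and a sum over $n\mid N^\infty$. By Parseval, the latter has value $\int|P|^2\prod|L_\ell(z_\ell)|^2$ at $s=0$, where
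\[
L_\ell(z)=\sum_{j\ge0}a_{\ell^j}\ell^{-j}z^j=\frac1{(1-\alpha z)(1-\alpha'z)},\qquad|\alpha|,|\alpha'|\le\ell^{-1/2}.
\]
Take $w_{f,\ell}=|L_\ell|^2/\int|L_\ell|^2$, and compare with the case $P=1$.
\end{proof}

\section{Proof of the degree bound}\label{S:degree}

We now prove Theorem~\ref{T:degree}. For $B\subset\Jac Y$ of dimension $d$, put $\rho(B)=\chi(B)/(\vol Y)^d$. If $\pi$ is a change-of-level map of degree $m$, then $\pi_*\pi^*=m$, so $\chi(\pi^*B)\le m^d\chi(B)$ and $\rho(\pi^*B)\le\rho(B)$. In view of \eqref{E:isog}, we may therefore assume that $N\ge5$.

Let $B$ be isogenous to $A_f$. Let $M$ be the level of $f$, let $E=E_f$, and let $H=H(A_f)$. By \eqref{E:isog}, it suffices to prove
\begin{equation}\label{E:goal}
\rho(B)\gg e^{2h(A_f)-O(\eps)H},
\end{equation}
where the constant in $O(\eps)$ depends only on $d$.

\begin{enumerate}
\item (Remove the primes of $D$ in pairs.)
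Suppose that $B\subset J$, in the notation of Lemma~\ref{L:Ribet}. Then $V_B$ is a $1$-dimensional $E$-vector space on which $T_\ell$ acts as $a_\ell$. So its image in $\Lambda_{p'}(J')_\Q$ is an $E$-line in the $A_f$-isotypic part. That part is $\Hom(J',A_f)_\Q\otimes_E\Lambda_{p'}(A_f)_\Q$, and the second factor is $1$-dimensional because $A_f$ is toric at $p'$. Hence the line is $u^*\Lambda_{p'}(A_f)_\Q$ for some $u\colon J'\to A_f$. In other words, it is $V_{B'}$ for the subvariety $B'=u^\vee(A_f^\vee)$ of $J'$.

The embedding is isometric with saturated image, so $\Lambda_p(J)\cap V_B$ and $\Lambda_{p'}(J')\cap V_{B'}$ have the same discriminant. Lemma~\ref{L:monodromy}, applied twice, gives $\chi(B')\le c_p(B)c_{p'}(B')\chi(B)$. Also
\[
\frac{\vol Y'}{\vol X_1^{Dpp'}(N)}=\frac{(p+1)(p'+1)}{(p-1)(p'-1)}>1 .
\]
Thus $\rho(B')\le c_p(B)c_{p'}(B')\rho(B)$. Pull $B'$ back to $X_1^D(Npp')$, and repeat until the discriminant is $1$.

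By Lemma~\ref{L:centers}, the whole process multiplies $\rho$ by at most $\prod_pc_p(A')c_p(A'')$, the product being over the primes of the original discriminant. This is $\ll e^{O(\eps)H}$ by Lemma~\ref{L:height}(a) and \eqref{E:isog}. \emph{So we may assume that $D=1$.}

\item (Write $\rho(B)$ as a Gram determinant.)
Let $J=\Jac X_1(N)$ and $A=B^\vee$, and let $u\colon J\to A$ be dual to the inclusion. Choose orthonormal coordinates on $\Lie J_\C$ such that the first $d$ axes span $\Lie B_\C$. The differentials of the first $d$ coordinates descend to $A$. They give $B$ the volume $\chi(B)$. Since $B\to A$ has degree $\chi(B)^2$, they give $A$ the volume $\chi(B)^{-1}$. Changing to a basis $\omega_1,\ldots,\omega_d$ of the N\'eron differentials yields
\[
\det\langle u^*\omega_i,u^*\omega_j\rangle=\rho(B)\,e^{-2h(A)} .
\]

By \eqref{E:old}, the composites of the $\beta_{r*}$ with $\Jac X_1(M)\to A_f$ form an $E$-basis of $\Hom(J,A_f)_\Q$. So there are a nonzero $P=\sum c_rz^{(r)}$ with coefficients in $E$ and an $E$-linear identification of $\HH^0(A,\Omega^1)$ with $E$ under which $u^*$ is
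\[
\alpha\longmapsto\sum_{\sigma\colon E\to\C}\sigma(\alpha P)\,\omega_{\sigma f}.
\]
The N\'eron differentials form a lattice $\mathfrak a\subset E$ that is stable under the order $\OO=\End A$. For any polynomial $Q$ over $E$ in the $z_\ell$, put
\[
I(Q)=\prod_\sigma\int|\sigma Q|^2\prod_\ell w_{\sigma f,\ell}.
\]
Distinct conjugates of $f$ span orthogonal old spaces, so Lemma~\ref{L:norm} gives
\begin{equation}\label{E:Gram}
\rho(B)=e^{2h(A)}\,|\disc\mathfrak a|\;I(P)\prod_\sigma\|\omega_{\sigma f}\|^2 .
\end{equation}

\item (Find a small extreme coefficient of $P$.)
Given $Q\ne0$ and $\ell$, let $Q_-$ and $Q_+$ be the lowest and highest nonzero coefficients of $Q$ as a polynomial in $z_\ell$. Parseval and the bound $w_{\sigma f,\ell}\ge\kappa_\ell$ give $I(Q)\ge\kappa_\ell^dI(Q_-)$. If only one power of $z_\ell$ occurs, then $I(Q)=I(Q_-)$. Otherwise, keeping both extreme terms and using the AM--GM inequality for each $\sigma$ gives $I(Q)\ge(2\kappa_\ell)^d\sqrt{I(Q_-)I(Q_+)}$. Since $\kappa_\ell\ge1/2$ for $\ell>200$, in both cases
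\[
I(Q)\ge\min\bigl(I(Q_-),I(Q_+)\bigr)\qquad\text{for }\ell>200 .
\]

Start with $Q=P$, and go through the primes $\ell\mid N$ in increasing order. If $\ell\le200$ or $\ell\mid M$, replace $Q$ by $Q_-$. Otherwise, replace it by whichever of $Q_\pm$ has the smaller value of $I$. We end with a nonzero coefficient $c_s$ of $P$. Since $\prod_{\ell\mid M}\kappa_\ell^d\gg M^{-\eps}$, it satisfies
\begin{equation}\label{E:coefficient}
I(P)\gg M^{-\eps}\,|\Nm_{E/\Q}c_s|^2 .
\end{equation}

\item (Move that coefficient to the front.)
Let $R$ be the product of $\ell^{v_\ell(N)}$ over the primes at which $Q_+$ was chosen. Then $R$ is prime to $M$. Let $W=\mat{Rx}{y}{Nz}{Rt}$ be an integral matrix of determinant $R$; it defines an Atkin--Lehner automorphism of $X_1(N)_\C$. For $r\mid N/M$, write $r=r_1r_2$ with $r_1\mid R$ and $r_2$ prime to $R$, and put $r'=Rr_2/r_1$. Then
\[
\begin{pmatrix}r&0\\0&1\end{pmatrix}W
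=r_1\begin{pmatrix}r_1x&r_2y\\Nz/(Rr_2)&Rt/r_1\end{pmatrix}\begin{pmatrix}r'&0\\0&1\end{pmatrix},
\]
and the first matrix on the right lies in $\Gamma_0(M)$. Hence $W^*\beta_r^*\omega_{\sigma f}=\sigma(\zeta_r)\beta_{r'}^*\omega_{\sigma f}$ for all $\sigma$, where the root of unity $\zeta_r\in E$ is a value of the character of $f$.

Define $\psi\colon X_1(N)_\C\to A_\C$ by $\psi(\xi)=u([W\xi-W\infty])$. It pulls $\alpha$ back to $\sum_\sigma\sigma(\alpha P')\omega_{\sigma f}$, where $P'=\sum\zeta_rc_rz^{(r')}$. These forms have rational $q$-expansions, and $\psi(\infty)=0$. So $\psi$ equals each of its conjugates, and is defined over $\Q$.

\item (Use integrality.)
By construction, $z^{(s')}$ is the lexicographically least monomial of $P'$. So no other monomial of $P'$ divides it. In the notation of Lemma~\ref{L:integral}, we then have $b_n=0$ for the proper divisors $n$ of $s'$, and $b_{s'}(\alpha)=\Tr_{E/\Q}(\zeta_sc_s\alpha)$. By that lemma, $\Tr_{E/\Q}(\zeta_sc_s\mathfrak a)\subset\Z$. As $\mathfrak a$ is an $\OO$-module, $\zeta_sc_s\mathfrak a$ lies in the trace dual of $\OO$. Therefore
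\begin{equation}\label{E:dual}
|\Nm_{E/\Q}c_s|^2\,|\disc\mathfrak a|\ge|\disc\OO|^{-1}\ge H^{-O(1)},
\end{equation}
the last inequality by Lemma~\ref{L:MW}(b,c).

\item (Combine the estimates.)
Hoffstein and Lockhart \cite{HL} give $\|\omega_{\sigma f}\|^2\gg M^{-\eps}$. Together with \eqref{E:Gram}, \eqref{E:coefficient}, and \eqref{E:dual}, this yields
\[
\rho(B)\gg e^{2h(A)}M^{-O(\eps)}H^{-O(1)} .
\]
Now Lemma~\ref{L:height}(b) and \eqref{E:isog} give \eqref{E:goal}.\qed
\end{enumerate}

\section{Proof of main theorem ignoring the level}\label{S:main}

Let $\phi$ be as in Theorem~\ref{T:main}, with $k\subset\C$. Put $Y=X_1^D(N)$ and $J=\Jac Y$. In this section we bound $D$, the newforms involved in $\phi$, and the curve $X_\C$. Implied constants depend only on $g$ and $n$.

\begin{enumerate}
\item (Pass to $\Q$.)
Let $Z=\Res_{k/\Q}\Jac X$, with its principal polarization. The sum of the $n$ conjugates of $\phi^*$ is a $\Q$-homomorphism $u\colon Z\to J$. Each conjugate multiplies lengths in the Lie algebra by $\sqrt{\deg\phi}$. So \eqref{E:RH} shows that the operator norm of $u$ is $\ll\sqrt{\vol Y}$.

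Among the isogeny factors $A_f$ of $u(Z)$, choose one with $H=H(A_f)$ maximal. It has dimension $d\le gn$. Over $k$, the variety $\Jac X$ is an isogeny factor of $u(Z)$. By Lemma~\ref{L:MW}(a) and the lower bound on the stable height of a complementary factor, $\hst(Z)=n\hst(\Jac X)\le O(H)$.

\item (Bound the newforms.)
Give $A_f$ a polarization of degree at most $H^{O(1)}$. Lemma~\ref{L:MW}(c), applied to $A_f\times Z$, shows that $\Hom(A_f,Z)_\Q$ is spanned by homomorphisms of operator norm at most $H^{O(1)}$. One of them, say $v$, has $uv\ne0$. Let $B=uv(A_f)\subset J$. Comparing volumes gives $\chi(B)\le H^{O(1)}(\vol Y)^d$.

Theorem~\ref{T:degree} with $\eps=1$ and \eqref{E:isog} now give $e^H\le H^{O(1)}$. Thus $H$ is bounded. By Lemma~\ref{L:height}(b), every newform occurring in $u(Z)$ has bounded level. These newforms therefore lie in a finite Galois-stable set $\calF$ depending only on $g$ and $n$. Their levels are divisible by $D$, so $D$ is bounded.

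\item\label{Step:descent} (Bound the curve.)
Let $K$ be a number field over which all geometric homomorphisms between the $A_f$ with $f\in\calF$ are defined. Every abelian subvariety of $u(Z)_{\Qbar}$ is then defined over $K$. In particular $\phi^*\Jac X$ is, and hence so is $\phi^*\HH^0(X,\Omega^1)$. By the end of Section~\ref{S:Shimura}, the subfield $\phi^*\Qbar(X)$ of $\Qbar(Y)$ is stable under $\operatorname{Gal}(\Qbar/K)$. So $X_{\Qbar}$ and $\phi$ descend to $K$.

The Jacobian of the descended curve is $K$-isogenous to a subvariety of $u(Z)_K$, so it has good reduction outside a fixed finite set. By the theorems of Faltings \cite{Fal} and Torelli, there are only finitely many possibilities for $X_\C$.
\end{enumerate}

\section{Level analysis}\label{S:level}

By Section~\ref{S:main}, we may now fix $D$, the complex curve $X$, and an integer $M$ divisible by $N_f$ for every newform $f$ that occurs. Constants may depend on these data, but not on $N$ or $\phi$.

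Fix a basis $\eta_1,\ldots,\eta_g$ of $\HH^0(X,\Omega^1)$, and let $F=(\phi^*\eta_1,\ldots,\phi^*\eta_g)$. Use \eqref{E:old} to write $F=\sum_rF_r$, where the entries of $F_r$ are combinations of the forms $\beta_r^*\omega_f$. For $\ell\nmid D$, let $e_-\le e_+$ be the least and greatest values of $v_\ell(r)$ with $F_r\ne0$. Call $e_+-e_-$ the \textsf{width} of $\phi$ at $\ell$. We must bound all the widths.

Let $\mathbf G$ be the norm $1$ group of $\calB$. The group $\mathbf G(\Q)$ acts on the holomorphic maps and forms on $\hh$ that are invariant under some congruence subgroup. By strong approximation, this extends to an action of $\mathbf G(\A_{\mathrm{fin}})$ with open stabilizers. In particular, $\mathbf G(\Q_\ell)=\SL_2(\Q_\ell)$ acts. Put $n^+(x)=\mat1x01$ and $n^-(y)=\mat10y1$. Let $K(j)$ be the principal congruence subgroup of $\SL_2(\Z_\ell)$ of level $\ell^j$.

\begin{lemma}\label{L:stabilizer}
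If $n^+(x)$ fixes $F$, then $v_\ell(x)\ge-e_-$. If $n^-(y)$ fixes $F$, then $v_\ell(y)\ge e_+$.
\end{lemma}

\begin{proof}
The stabilizer of $F$ in either unipotent group is open, so it is a $\Z_\ell$-module, and it is normalized by $\diag(\Z_\ell^\times,1)$. The automorphic form on $\calB^\times(\A)$ attached to $F$ is invariant under the matrices $\diag(a,1)$ with $a$ a unit away from $D$, and under the units at $D$. These elements realize every reduced norm in $\widehat\Z^\times$, so the automorphic form has the same unipotent stabilizers as $F$.

Suppose that it is fixed by $n^+(\ell^{-i}\Z_\ell)$ and $n^-(\ell^j\Z_\ell)$, with $i\le j$. Together with $\diag(\Z_\ell^\times,1)$, these generate a diagonal conjugate of the $\ell$-component of $U_1(\ell^{j-i})$. By local newform theory \cite{Cas}, $F_r\ne0$ then implies $i\le v_\ell(r)\le j$. Taking $j$ large gives the first claim, and taking $i$ very negative gives the second.
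\end{proof}

When treating a given $\ell$, we conjugate the identification $\mathbf G(\Q_\ell)=\SL_2(\Q_\ell)$ by a power of $\diag(\ell,1)$, so as to arrange that $e_-=0$. Then $e_+$ is the width. Write $F=F^0+F^1$, where $F^0$ collects the terms with $v_\ell(r)$ least. Put $m=v_\ell(M)$ and $\gamma=n^+(1/\ell)$. Then
\begin{equation}\label{E:split}
K(m)\text{ fixes }F^0,\qquad\gamma F^1=F^1,\qquad\gamma F-F=\gamma F^0-F^0\ne0 .
\end{equation}

\begin{lemma}\label{L:width}
The width of $\phi$ at $\ell$ is at most $2v_\ell(M)+6$.
\end{lemma}

\begin{proof}
The map $\psi=[\gamma\phi-\phi]\colon\hh\to\Jac X$ has differential $\gamma F^0-F^0$, which is fixed by $K(m+2)$. So $\delta\mapsto\delta\psi-\psi$ is a homomorphism from $K(m+2)$ to the group of constant maps. Hence commutators in $K(m+2)$ fix $\psi$. Commutators of lower unipotent elements with $\diag(a,a^{-1})$, for $a=1+\ell^{m+2}$, include every $n^-(y)$ with $v_\ell(y)\ge2m+5$.

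Suppose that the width is at least $2m+7$. By Lemma~\ref{L:stabilizer}, the orbit of $\phi$ under $n^-(\ell^{2m+5}\Z_\ell)$ has at least $\ell^2\ge4$ elements. For $\delta$ in this group, $\delta\psi=\psi$. This is a linear equivalence of degree $2$ divisors on $X$, at each point of $\hh$:
\[
\delta\gamma\phi+\phi\ \sim\ \gamma\phi+\delta\phi .
\]
If $\delta\phi\ne\phi$, the divisors differ at a general point, since $\phi$ appears only on the left. Then $X$ is hyperelliptic, with involution $\iota$, and $\delta\phi=\iota\circ\gamma\phi$. So the orbit has at most two elements, a contradiction.
\end{proof}

\begin{lemma}\label{L:large}
There is $\ell_0$, independent of $N$ and $\phi$, such that the width at every $\ell>\ell_0$ is $0$.
\end{lemma}

\begin{proof}
Otherwise, there is a sequence of maps $\phi$ with positive width at primes $\ell\to\infty$. We may assume that $\ell\nmid M$. We will show that $F^0$ and $F^1$ become statistically independent, and that this contradicts the equations of $X$.

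\begin{enumerate}
\item (Take expansions at all points.)
Given $s\in\SL_2(\mathbb R)$, pull $F$ back to the unit disc by $w\mapsto s\cdot i\frac{1+w}{1-w}$, and write the result as $(x+x'w+\cdots)\,dw$. This defines a function $j=(x,x')$, with values in $\C^g\times\C^g$, on the probability space $\mathbf G(\Q)\backslash\mathbf G(\A)$. By the Schwarz lemma and Cauchy's estimate, $j$ is bounded in terms of $X$. Define $j^0$ and $j^1$ from $F^0$ and $F^1$ in the same way. Rotating $w$ shows that the distribution of each is invariant under $(x,x')\mapsto(\lambda x,\lambda^2x')$ for $|\lambda|=1$. In particular, each has mean $0$. The $L^2$-norm of the first coordinate $x$ is a fixed multiple of the norm of the form.

\item (Bound the norms below.)
Let $\psi\colon Y\to\Jac X$ be a nonconstant morphism from any congruence quotient, and let $\Theta$ be the theta divisor. Since $3\Theta$ is very ample, $\gon Y\le3\deg\psi^*\Theta$. So \eqref{E:gon} gives
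\[
\|d\psi\|^2\gg\deg(\psi^*\Theta)/\vol Y\gg1 .
\]
Applied to $[\gamma\phi-\phi]$, this gives $\|F^0\|\gg1$, by \eqref{E:split}. The element $\delta=n^-(1)$ fixes $F^0$, but it moves $F$ by Lemma~\ref{L:stabilizer}. So the map $[\delta\phi-\phi]$ gives $\|F^1\|\gg1$. Finally, $\gon Y\le\gon X\cdot\deg\phi$ for $Y=X_1^D(N)$. Hence, for each fixed nonzero $\eta\in\HH^0(X,\Omega^1)$,
\begin{equation}\label{E:nondegenerate}
\|\phi^*\eta\|^2\gg\deg\phi/\vol Y\gg1 .
\end{equation}

\item (Prove independence.)
Let $S=\ell^{-1}\sum_{t=0}^{\ell-1}\gamma^t$. For $\ell\nmid t$, we have $\gamma^t\in K(0)\diag(\ell,\ell^{-1})K(0)$. Let $\xi$ be a $K(0)$-invariant $L^2$-function of mean $0$. The bound of Gelbart and Jacquet \cite{GJ} towards the Ramanujan conjecture, transferred by Jacquet--Langlands, gives $|\langle\gamma^t\xi,\xi\rangle|\ll\ell^{-1/2}\|\xi\|^2$. Thus $\|S\xi\|\ll\ell^{-1/4}\|\xi\|$.

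The functions $a=j-Sj$ and $b=Sj$ are uniformly bounded. Since $Sj^1=j^1$, we have $a=j^0-Sj^0$. It follows that $\|j^0\|\ll1$, and that $\|a-j^0\|=\|b-j^1\|\to0$. For bounded Lipschitz functions $\Phi$ and $\Psi$, the $\gamma$-invariance of $j^1$ gives
\[
\int\Phi(j^0)\Psi(j^1)=\int S\bigl(\Phi(j^0)\bigr)\Psi(j^1)=\int\Phi(j^0)\int\Psi(j^1)+o(1).
\]
So, along a subsequence, the distribution of $(a,b)$ converges to a product $\mu_0\times\mu_1$ of compactly supported, rotation-invariant probability measures. Moments converge too, since $a$ and $b$ are bounded. By Step~2, the support of each $\mu_i$ contains a point with nonzero first coordinate.

\item (Apply the equations of $X$.)
Let $(x,x')$ and $(y,y')$ lie in the supports of $\mu_0$ and $\mu_1$. Since $j=a+b$, any polynomial equation that holds for all values of $j$ along the sequence holds for $(x+\lambda y,\,x'+\lambda^2y')$ when $|\lambda|=1$, and hence for all $\lambda\in\C$. We claim that $x$ and $y$ are linearly dependent.

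If $g\ge3$, then $x+\lambda y$ lies on the cone over the canonical image of $X$ for all $\lambda$. That image is an irreducible curve that is not a line, so the claim follows.

If $g=2$, write $X$ as $v^2=\mathcal S(1,t)$ with $\mathcal S$ a squarefree binary sextic, and take $\eta_1=dt/v$ and $\eta_2=t\,dt/v$. From $t=\eta_2/\eta_1$ and $v=dt/\eta_1$, we find that every value $(z,z')$ of $j$ satisfies $(z_1z_2'-z_2z_1')^2=\mathcal S(z_1,z_2)$. Hence $\mathcal S(x+\lambda y)$ is a square in $\C[\lambda]$. If $x$ and $y$ were independent, it would be squarefree of degree at least $5$. This proves the claim.

Both $x$ and $y$ can be nonzero, so all such $x$ and $y$ lie on a single line through $0$ in $\C^g$. A nonzero linear form vanishing on that line corresponds to an $\eta\ne0$ with $\|\phi^*\eta\|\to0$. This contradicts \eqref{E:nondegenerate}.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{T:main}]
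Consider the pairs $(f,r)$ such that $\beta_r^*\omega_f$ occurs in $F$. Let $r_0$ be the greatest common divisor of these $r$, and let $N_0$ be the least common multiple of the integers $N_fr/r_0$. Then $r_0N_0\mid N$. Lemmas \ref{L:width} and~\ref{L:large} bound $N_0$. The inclusion \eqref{E:factor} holds for $\beta_{r_0}\colon X_1^D(N)\to X_1^D(N_0)$ over $\C$, and hence over $k$. So $\phi$ factors through $\beta_{r_0}$ over $k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
(a) By Theorem~\ref{T:main}, each such curve is dominated by one of finitely many curves $X_1^D(N_0)_k$. Apply the classical de Franchis--Severi theorem to each of these.

(b) We follow the argument of \cite[Section~4]{BGGP}. If $\phi\colon Y\to X$ is the given map, then \eqref{E:gon} and \eqref{E:RH} give $\gon X\ge\gon Y/\deg\phi\gg g-1$. So the genus is bounded, and (a) applies.

(c) For squarefree $N$, the Jacobian of $X_0^D(N)$ is semistable everywhere, so all its endomorphisms, and hence all its abelian subvarieties, are defined over $\Q$ \cite{Rib75}. As in Step~\ref{Step:descent} of Section~\ref{S:main}, the target curve and the map descend to $\Q$. Apply (b).
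\end{proof}

\begin{thebibliography}{BGGP05}

\bibitem[Abr96]{Abr} D. Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Internat. Math. Res. Notices (1996), 1005--1011.

\bibitem[AH26]{AH} E. Assaf and S. Hashimoto, \emph{Hyperelliptic Atkin--Lehner quotients of Shimura curves}, arXiv:2606.25153.

\bibitem[BGGP05]{BGGP} M. Baker, E. Gonz\'alez-Jim\'enez, J. Gonz\'alez, and B. Poonen, \emph{Finiteness results for modular curves of genus at least 2}, Amer. J. Math. 127 (2005), 1325--1387.

\bibitem[BCPS25]{BCPS} R. van Bommel, E. Costa, B. Poonen, and P. Srinivasan, \emph{Curve equations from expansions of 1-forms at a nonrational point}, arXiv preprint, June 2025.

\bibitem[BC91]{BC} J.-F. Boutot and H. Carayol, \emph{Uniformisation $p$-adique des courbes de Shimura}, Ast\'erisque 196--197 (1991), 45--158.

\bibitem[BK94]{BK} A. Brumer and K. Kramer, \emph{The conductor of an abelian variety}, Compositio Math. 92 (1994), 227--248.

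\bibitem[Buz97]{Buz} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. 87 (1997), 591--612.

\bibitem[Car86]{Car} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 409--468.

\bibitem[Cas73]{Cas} W. Casselman, \emph{On some results of Atkin and Lehner}, Math. Ann. 201 (1973), 301--314.

\bibitem[CS01]{CS} B. Conrad and W. Stein, \emph{Component groups of purely toric quotients}, Math. Res. Lett. 8 (2001), 745--766.

\bibitem[DI95]{DI} F. Diamond and J. Im, \emph{Modular forms and modular curves}, CMS Conf. Proc. 17 (1995), 39--133.

\bibitem[Edi91]{Edi} B. Edixhoven, \emph{On the Manin constants of modular elliptic curves}, Progr. Math. 89 (1991), 25--39.

\bibitem[Fal83]{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

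\bibitem[GR14]{GR} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014), 2057--2108.

\bibitem[GJ78]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978), 471--542.

\bibitem[Gro72]{SGA} A. Grothendieck, \emph{Mod\`eles de N\'eron et monodromie}, SGA 7 I, Expos\'e IX, Lecture Notes in Math. 288 (1972).

\bibitem[Ham26]{Ham} M. M. Hamidi, \emph{On the comparison of the $D$-new modular degree and the Shimura degree of modular abelian varieties}, arXiv:2607.23244.

\bibitem[Hel07]{Hel} D. Helm, \emph{On maps between modular Jacobians and Jacobians of Shimura curves}, Israel J. Math. 160 (2007), 61--117.

\bibitem[HL94]{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994), 161--181.

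\bibitem[JS22]{dJS} R. de Jong and F. Shokrieh, \emph{Faltings height and N\'eron--Tate height of a theta divisor}, Compos. Math. 158 (2022), 1--32.

\bibitem[Kha03]{Kha} C. Khare, \emph{On isomorphisms between deformation rings and Hecke rings}, Invent. Math. 154 (2003), 199--222.

\bibitem[MW94]{MW94} D. Masser and G. W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. 215 (1994), 641--653.

\bibitem[MW95]{MW95} D. Masser and G. W\"ustholz, \emph{Factorization estimates for abelian varieties}, Publ. Math. IH\'ES 81 (1995), 5--24.

\bibitem[PS25]{PS} O. Padurariu and F. Saia, \emph{Shimura curve Atkin--Lehner quotients of genus at most two}, arXiv:2509.25368.

\bibitem[Pas24]{Pas} H. Pasten, \emph{Shimura curves and the abc conjecture}, J. Number Theory 254 (2024), 214--335.

\bibitem[Paz15]{Paz} F. Pazuki, \emph{Heights, ranks and regulators of abelian varieties}, arXiv:1506.05165.

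\bibitem[Rib75]{Rib75} K. Ribet, \emph{Endomorphisms of semi-stable abelian varieties over number fields}, Ann. of Math. 101 (1975), 555--562.

\bibitem[Rib77]{Rib77} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. 601 (1977), 17--51.

\bibitem[Rib90]{Rib90} K. Ribet, \emph{On modular representations of $\operatorname{Gal}(\Qbar/\Q)$ arising from modular forms}, Invent. Math. 100 (1990), 431--476.

\bibitem[RT97]{RT} K. Ribet and S. Takahashi, \emph{Parametrizations of elliptic curves by Shimura curves and by classical modular curves}, Proc. Natl. Acad. Sci. USA 94 (1997), 11110--11114.

\bibitem[Wat04]{Wat} M. Watkins, \emph{Explicit lower bounds on the modular degree of an elliptic curve}, arXiv:math/0408126.

\end{thebibliography}

\end{document}
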